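\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate}
\usepackage{hyperref}

\newtheorem{pro}{Proposition}[section]
\newtheorem{thm}[pro]{Theorem}
\newtheorem{cor}[pro]{Corollary}
\newtheorem{lem}[pro]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[pro]{Remark}
\newtheorem{dfn}[pro]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\cc}{\mathscr{C}}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\pa}{\partial}
\newcommand{\ep}{\varepsilon}
\newcommand{\SSi}{\operatorname{SS}}
\newcommand{\spec}{\operatorname{Spec}}

\title{Symplectic non-squeezing in o-minimal structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that Gromov's non-squeezing theorem holds for every continuous injective mapping that is definable in an o-minimal structure and has a symplectic differential almost everywhere. No Lipschitz or H\"older bound is assumed, and the structure need not be polynomially bounded. On convex domains, such mappings preserve Viterbo's spectral invariant of every continuous Hamiltonian, and hence the capacity of every open subset. The proof rests on a propagation theorem for involutive sets contained in a definable topological hypersurface.
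\end{abstract}
\maketitle

\section{Introduction}

Gromov's non-squeezing theorem \cite{gromov} says that a ball embeds symplectically in a cylinder only if its radius does not exceed that of the cylinder. It passes to uniform limits of smooth symplectic embeddings, which are the objects of $\cc^0$ symplectic geometry. Much less is known about mappings whose differential is merely symplectic almost everywhere, because smoothing destroys this equation.

Lipschitz mappings of this kind are considered in \cite{humiliere,joksimovic}, and piecewise linear ones in \cite{gratza,bd,jr}. F.~Jauberteau and Y.~Rollin \cite{jr} point out how few theorems of the smooth theory are available there, and wonder whether exotic phenomena occur. The singular set cannot simply be ignored: removing a two-dimensional subset from a ball of $\R^4$ can make it squeezable \cite{ssvz}. The question is thus whether continuity across the singular set restores rigidity.

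We answer this question for all mappings definable in an o-minimal structure. On a convex domain, a continuous definable injection with almost everywhere symplectic differential preserves the spectral invariant of every continuous Hamiltonian (Theorem \ref{main}). It therefore preserves Viterbo's capacity and satisfies non-squeezing (Corollary \ref{cor_squeeze}). We also obtain the Eliashberg--Gromov theorem for limits of such mappings (Corollary \ref{cor_eg}).

The main point is that the derivative is not assumed to be bounded in any way. Already the semialgebraic shear $(q,p)\mapsto(q,p+\nabla|q_1q_2|^{4/3})$ is not Lipschitz, and shears definable with the exponential need not be H\"older. Rescaling such mappings at a singular point need not produce a tangent mapping, and mollifying them gives no control of $\phi^*\omega$.

The proof attaches a sheaf to a continuous Hamiltonian by a limiting process, and then uses the involutivity theorem of M.~Kashiwara and P.~Schapira \cite{ks}. This scheme is due to S.~Guillermou \cite{guillermou1}, who used it to reprove the Eliashberg--Gromov theorem. Limits of sheaves are studied further in \cite{ai,gv}. For uniform limits of smooth mappings, the graphs of the approximations confine the microsupport of the limit. Here the approximating flows need not converge, and we only know that the microsupport lies in an energy hypersurface, which is not smooth. The new ingredient is Proposition \ref{pro_propagation}, which shows that the microsupport nevertheless follows the characteristics of this hypersurface across all its singularities. It can be compared with the rigidity of characteristics of smooth hypersurfaces under uniform limits \cite{opshtein,hls}.

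Throughout, $\omega$ is the standard symplectic form of $\R^{2n}$ and $\lambda=\frac12\omega(z,dz)$. We write $\lambda_x,\lambda_y,\lambda_z$ for this form in the variables $x,y,z$. The open ball of radius $r$ centered at the origin is $B^{2n}(r)$, and $Z^{2n}(r):=B^2(r)\times\R^{2n-2}$.

\section{Framework}

\subsection{O-minimal structures}\label{sect_omin}
An {\it o-minimal structure} consists of a Boolean algebra of subsets of $\R^m$ for each $m$. These algebras contain the semialgebraic sets and are stable under products and linear projections, and the subsets of $\R$ that occur are the finite unions of points and intervals. Their elements, and the mappings whose graphs are among them, are called {\it definable}.

We use freely $\cc^r$ cell decomposition, uniform finiteness, the dimension formula for fibers and the inequality $\dim(\overline A\setminus A)<\dim A$ (see \cite{dries,dm}). We also use the existence of Whitney stratifications compatible with finitely many definable sets \cite{loi}. A property holds at {\it generic} points of $A$ if it holds outside a closed definable subset of $A$ of smaller dimension. A definable mapping on an open set is $\cc^2$ near generic points, hence near almost every point.

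By a theorem of P.~Speissegger \cite{speissegger}, every o-minimal structure is contained in one that has the following property.
\begin{enumerate}
\item[(P)] A function on a connected definable open set is definable as soon as its partial derivatives are definable and $\cc^1$.
\end{enumerate}
Enlarging the structure only strengthens our statements. We therefore fix an o-minimal structure satisfying (P).

\begin{dfn}
Let $U\subset\R^{2n}$ be a definable open set. A {\it definable symplectic embedding} of $U$ is a continuous injective definable mapping $\phi:U\to\R^{2n}$ such that $\phi^*\omega=\omega$ almost everywhere.
\end{dfn}

By invariance of domain, such a mapping is a homeomorphism onto an open set.

\subsection{Spectral invariants}\label{sect_spectral}
Put $I:=(-1,2)$. A {\it Hamiltonian on} an open set $V\subset\R^{2n}$ is a continuous function $H$ with compact support in $[0,1]\times V$. We extend it by zero to $I\times\R^{2n}$ and set $\|H\|:=\int_0^1\max|H_s|\,ds$. If $\phi:V\to\R^{2n}$ is a continuous injection, $\phi_*H$ is the Hamiltonian on $\phi(V)$ given by $H_s\circ\phi^{-1}$. Note that $\|\phi_*H\|=\|H\|$.

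Suppose that $H$ is $\cc^3$ on $I\times\R^{2n}$. Let $\varphi_H^s$ be the flow of the vector field $X_H$ defined by $\omega(X_H,\cdot)=dH_s$, with $\varphi^0_H=\mathrm{id}$, and let
$$A_H(s,z):=\int_0^s(\lambda(X_H)+H)(u,\varphi_H^u(z))\,du .$$
Regarding $\varphi_H$ as a mapping on $I\times\R^{2n}$, Cartan's formula gives
\begin{equation}\label{eq_action}
\varphi_H^*\lambda=\lambda_z+dA_H-H_s(\varphi_H^s(z))\,ds .
\end{equation}
The {\it spectrum} of $H$ is $\spec(H):=\{A_H(1,z):\varphi_H^1(z)=z\}$. It contains $0$.

Let $\Sp:=\R^{2n}\cup\{\infty\}$ be the sphere, and $E:=I\times\Sp\times\R$, with coordinates $(s,b,t)$. We write the covectors of $E$ with positive $dt$-component as
$$\tau\,(dt-\sigma\,ds-p\,db),\qquad \tau>0 .$$
The set of these covectors is thus $J^1(I\times\Sp)\times(0,\infty)$, and its symplectic form is $\varpi=d(\tau\alpha)$, where $\alpha=dt-\sigma\,ds-p\,db$. Over $b\ne\infty$, we introduce coordinates $x,y\in\R^{2n}$ and $\theta\in\R$ by
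$$b=\tfrac12(x+y),\qquad p=\omega(y-x,\cdot),\qquad \theta=t-\tfrac12\omega(y,x).$$
Then
\begin{equation}\label{eq_alpha}
\alpha=d\theta-\sigma\,ds-\lambda_y+\lambda_x .
\end{equation}
The condition $p=0$ means that $x=y$, and in this case $\theta=t$.

Let $G$ be a $\cc^\infty$ Hamiltonian supported in $(0,1)\times\R^{2n}$. By (\ref{eq_action}) and (\ref{eq_alpha}), the equations
\begin{equation}\label{eq_legendrian}
y=\varphi_G^s(x),\qquad \sigma=G_s(y),\qquad\theta=A_G(s,x)
\end{equation}
define a Legendrian submanifold. It is the zero section for large $b$, so it extends to a Legendrian submanifold $\Lambda_G$ of $J^1(I\times\Sp)$.

By \cite{chaperon,chekanov}, there is a smooth function $S$ on $I\times\Sp\times\R^N$ such that
$$\Lambda_G=\{t=S,\ \sigma=\pa_sS,\ p=\pa_bS\ :\ \pa_\xi S=0\},$$
and which equals $Q(\xi)=|\xi_+|^2-|\xi_-|^2$ for $\xi=(\xi_+,\xi_-)$ outside a compact set. Reparametrizing $s$ where $G$ vanishes, we can take $S$ independent of $s$ for $s\ge1$.

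Choose a box $R=\{|\xi_+|\le r,\ |\xi_-|<r\}$ whose interior contains this compact set, and let $i$ be the index of $Q$. With coefficients in $\kk=\mathbb Z/2$, let $\mu_0$ be the generator of $H_c^{2n+i}(\Sp\times R)$. The {\it spectral invariant} $c(G)$ is the infimum of the numbers $t$ such that $\mu_0$ has a nonzero restriction to the closed subset $\{S(1,\cdot)\le t\}$ of $\Sp\times R$. Shrinking $\xi_+$ and expanding $\xi_-$ outside the box shows that this is the minimax $c_+(\varphi_G^1)$ of C.~Viterbo \cite{viterbo}.

We need the following classical properties (see \cite{viterbo}).
\begin{enumerate}[(V1)]
\item We have $|c(G)-c(G')|\le\|G-G'\|$. Hence $c$ extends to all Hamiltonians, with the same inequality.
\item We have $c(\psi_*H)=c(H)$ for every affine symplectic mapping $\psi$.
\item The number $c(V):=\sup\{c(H): H\text{ Hamiltonian on }V\}$ is a symplectic capacity of the open set $V\subset\R^{2n}$, and $c(B^{2n}(r))=c(Z^{2n}(r))=\pi r^2$.
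\end{enumerate}

\subsection{Microsupports}\label{sect_sheaves}
For a closed subset $Z$ of a manifold and $p\in Z$, the cones $C_p(Z)$ and $C_p(Z,Z)$ consist, in a chart, of the limits of $a_j(p_j-p)$ and of $a_j(p_j-p_j')$ respectively. Here $a_j>0$, and $p_j,p_j'\in Z$ tend to $p$.

A closed subset $Z$ of a symplectic manifold is {\it involutive} if $C_p(Z,Z)^\perp\subset C_p(Z)$ for all $p\in Z$, where $\perp$ denotes the symplectic orthogonal. If such a set is contained near $p\in Z$ in a $\cc^1$ submanifold $N$, possibly with boundary, then $C_p(Z,Z)\subset T_pN$, and so
\begin{equation}\label{eq_involutive}
(T_pN)^\perp\subset C_p(Z).
\end{equation}

A complex $F$ of sheaves of $\kk$-vector spaces on a manifold $X$ has a {\it microsupport} $\SSi(F)$, which is a closed conic subset of $T^*X$. We use the following facts.
\begin{enumerate}[(M1)]
\item If $\pi:X\times X'\to X$ is proper on the support of $F$, then every $(x;\xi)\in\SSi(R\pi_*F)$ comes from a point $(x,x';\xi,0)\in\SSi(F)$ \cite[Proposition 5.4.4]{ks}.
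\item If $\SSi(F)$ lies in the zero section over an open set, then the cohomology sheaves of $F$ are locally constant on this set \cite[Proposition 5.4.5]{ks}.
\item The set $\SSi(F)$ is involutive \cite[Theorem 6.5.4]{ks}.
\item If $F$ is the cone of $\bigoplus_jF_j\to\prod_jF_j$, then $\SSi(F)\subset\bigcap_k\overline{\bigcup_{j\ge k}\SSi(F_j)}$ (see \cite[Section 5]{guillermou1} and \cite[Proposition 3.4]{gv}).
\end{enumerate}
The cone in (M4) may be unbounded, so we work in the unbounded derived category. The book \cite{ks} treats bounded complexes; for the extension to the unbounded case we refer to \cite{rs,guillermou2}.

\section{Definable mappings preserving a two-form}

Our hypothesis on $\phi$ only concerns generic points. We first check that it carries over to all submanifolds.

\begin{lem}\label{lem_strata}
Let $\Gamma$ be the graph of a continuous definable mapping $g$ on an open set of $\R^k$, and let $\beta$ be a differential form with continuous coefficients near $\Gamma$. If the restriction of $\beta$ to $\Gamma$ vanishes at generic points, then $\beta$ vanishes on every definable $\cc^1$ submanifold $M\subset\Gamma$.
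\end{lem}
\begin{proof}
Take a Whitney stratification of $\Gamma$ compatible with $M$. The union of the $k$-dimensional strata is dense in $\Gamma$, and $\beta$ vanishes on them. Let $q$ belong to a stratum that is open in $M$. Then $q$ is the limit of points $q_j$ of a single $k$-dimensional stratum $Y$, and we may assume that $T_{q_j}Y$ converges. By Whitney's condition $(a)$, the limit contains $T_qM$. Hence $\beta$ vanishes on $T_qM$. Such points $q$ are dense in $M$.
\end{proof}

The next lemma will take the place of a bound on the derivative. It is a generic version of a theorem of W.~Paw\l ucki \cite{pawlucki} (see \cite{tv} for the o-minimal setting). We include a proof.

\begin{lem}\label{lem_boundary}
Let $N\subset\R^m$ be a definable set which is a topological manifold of dimension $d+1$, with definable boundary $M$. Then $N$ is a $\cc^1$ submanifold with boundary near generic points of $M$.
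\end{lem}
\begin{proof}
Up to a set of smaller dimension, $M$ is a finite union of graphs of definable $\cc^1$ mappings over open subsets of coordinate $d$-planes. We treat one of these graphs and flatten it. We may thus assume that $M$ is open in $\R^d\times\{0\}\subset\R^d\times\R^{m-d}$.

Take a $\cc^1$ cell decomposition of $\R^d\times\R\times\R^{m-d}$ compatible with $\{r=0\}$ and with
$$\tilde N:=\{(x,r,y):(x,y)\in N,\ r=|y|>0\}.$$
A generic point $x_0$ of $M$ lies in an open cell $C$ of $\R^d$. Every cell of $\tilde N$ accumulating at $(x_0,0,0)$ projects onto the lowest band $\{x\in C,\ 0<r<a(x)\}$. As $\dim\tilde N=d+1$, such a cell is the graph of a $\cc^1$ mapping $g$ on this band, and $|g(x,r)|=r$. There is exactly one such cell, because $N\setminus M$ accumulates at $(x_0,0)$ and is locally connected at this point.

Let $\zeta$ be a partial derivative of a component of $g$. The frontier of its graph in $\R^{d+1}\times[-\infty,+\infty]$ has dimension at most $d$. Hence, for generic $x$, the set of limit values of $\zeta$ at $(x,0)$ is finite. It is also connected, so it is a single point. Thus $\zeta$ extends continuously to $r=0$ near generic points, with values in $[-\infty,+\infty]$.

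Since $|g(x,r)|=r$, the mean value theorem shows that the extension of $\pa_xg$ vanishes at $r=0$, and that the extension of $\pa_rg$ is a unit vector there. Consequently $(x,r)\mapsto(x,g(x,r))$ is a $\cc^1$ embedding up to $r=0$.
\end{proof}

We now come to the propagation result. The set $Z$ below is not assumed to be definable.

\begin{pro}\label{pro_propagation}
Let $\varpi$ be a symplectic form on an open subset $\Omega$ of a Euclidean space. Let $D\subset\R^k$ be a definable open set and $\eta$ a two-form with polynomial coefficients on $D$, which we also regard as a form on $D\times I$. Let $f:D\times I\to\Omega$ be a definable topological embedding such that $f^*\varpi=\eta$ at generic points.

If $Z$ is a closed involutive subset of $\Omega$ contained in $f(D\times I)$, then $f^{-1}(Z)$ is a union of fibers $\{w\}\times I$.
\end{pro}
\begin{proof}
Set $Y:=f^{-1}(Z)$ and $Y_w:=\{s\in I:(w,s)\in Y\}$. Call $w\in D$ {\it bad} if $Y_w$ is neither empty nor equal to $I$, and suppose that bad points exist. Among the definable subsets of $D$ containing all the bad points, choose one, $A$, of least dimension $d$. We may take it closed in $D$. By minimality, a property that holds at generic points of $A$ holds at some bad point.

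Decompose $A\times I$ into $\cc^1$ cells on which $f$ is $\cc^1$. Being injective, $f$ is an immersion at generic points of each cell. After a refinement, it is an immersion on all the cells of dimension $d+1$. Over generic points of $A$ it is then also an immersion on the cells of dimension $d$. Apply Lemma \ref{lem_boundary} to the image of each band together with an adjacent graph.

We obtain a bad point $w$ and an open neighborhood $C$ of $w$ in $A$, which is a $\cc^1$ manifold of dimension $d$, with the following properties.
\begin{enumerate}[(a)]
\item The restriction of $\eta$ to $C$ has constant rank $\rho$.
\item The set $C\times I$ is divided into bands by the disjoint graphs of finitely many $\cc^1$ functions, which we call {\it walls}. The mapping $f$ is a $\cc^1$ embedding on each band and on each wall.
\item If $\Gamma$ is a wall and $B$ an adjacent band, then $f(B\cup\Gamma)$ is a $\cc^1$ submanifold with boundary $f(\Gamma)$.
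\end{enumerate}
By Lemma \ref{lem_strata}, $f^*\varpi=\eta$ on all the bands and walls.

We claim that $Y\subset C\times I$ over a neighborhood of $w$ in $D$. Pick $s_1\notin Y_w$. Since $Y$ is closed, $s_1\notin Y_{w'}$ for all $w'$ close to $w$. If such a point $w'$ lies outside $A$, it is not bad, and so $Y_{w'}$ is empty. This proves the claim, and we shrink $C$ accordingly.

Consider now a band $B$ and a point $q\in Y\cap B$. As $f$ is a topological embedding, $Z$ is contained in $f(B)$ near $f(q)$. The vector $\pa_s$ lies in the kernel of $\eta$, so $\pm\pa_sf(q)$ is symplectically orthogonal to $T_{f(q)}f(B)$. By (\ref{eq_involutive}), $\pm\pa_s\in C_q(Y)$. Nagumo's theorem \cite{nagumo} states that a closed set is forward invariant under a smooth vector field that belongs to its tangent cone at every point. Hence each vertical segment of $B$ is either contained in $Y$ or disjoint from $Y$.

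Since $w$ is bad, the closed set $Y_w$ has a boundary point $s_0$ in $I$. By the above, $(w,s_0)$ lies on a wall $\Gamma$, and the segment over $w$ of one of the two adjacent bands is disjoint from $Y$. As $Y$ is closed, the nearby segments of this band are not contained in $Y$, so they are disjoint from $Y$ as well. Let $B$ be the other adjacent band. Near the point $p:=f(w,s_0)$ of $Z$, we then have
$$Z\subset N:=f(B\cup\Gamma).$$

The form $\varpi$ has rank $\rho$ on the tangent spaces of $f(B)$. By continuity, it has rank at most $\rho$ on $T_pN$, so its kernel on $T_pN$ has dimension at least $d+1-\rho$. On the hyperplane $T_pf(\Gamma)$ it has rank exactly $\rho$, so its kernel there has dimension $d-\rho$. Therefore some vector $v\in T_pN\cap(T_pN)^\perp$ is not tangent to $f(\Gamma)$. By (\ref{eq_involutive}), both $v$ and $-v$ belong to $C_p(Z)$, and hence to $C_p(N)$. This is impossible, because $C_p(N)$ is a half-space bounded by $T_pf(\Gamma)$.
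\end{proof}

To keep track of actions, we also need a primitive of $\phi^*\lambda-\lambda$.

\begin{lem}\label{lem_primitive}
Let $\phi$ be a definable symplectic embedding of a convex open set $U$. There is a continuous definable function $P$ on $U$ such that $dP=\phi^*\lambda-\lambda$ at generic points.
\end{lem}
\begin{proof}
Let $g(z):=(z,\phi(z))$ and $\beta:=\lambda_y-\lambda_z$. If $\gamma$ is a continuous definable path in $U$, then each coordinate of $g\circ\gamma$ is piecewise monotone, and we can set $J(\gamma):=\int_{g\circ\gamma}\beta$. In a definable family of paths the number of monotone pieces is bounded. The length of $g\circ\gamma$ is then at most a constant times its diameter. In particular, $J$ is continuous under uniform convergence within such a family.

We show that $J(\pa T)=0$ for every closed triangle $T\subset U$. Decompose $T$, in its own plane, into $\cc^2$ cells on which $g$ is $\cc^2$. The closure of each two-dimensional cell is parametrized by a continuous definable mapping $h$ on $[0,1]^2$ which is affine on vertical segments and $\cc^2$ on the open square. By Lemma \ref{lem_strata}, $(g\circ h)^*d\beta=0$ on the open square. Apply Stokes' formula on $[\ep,1-\ep]^2$ and let $\ep\to0$. This shows that $J$ vanishes on the boundary of the cell. Summing over the cells gives $J(\pa T)=0$.

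Fix $z_0\in U$ and set $P(z):=J([z_0,z])$. Then $P(z')-P(z)=J([z,z'])$. By the length bound, $P$ is continuous. Moreover, $dP=\phi^*\lambda-\lambda$ on every open cell on which $\phi$ is $\cc^2$. Property (P) shows that $P$ is definable on each such cell. Finitely many of these cells have dense union, so $P$ is definable by continuity.
\end{proof}

\section{Spectral invariants and non-squeezing}

We first show that $c(\phi_*H)$ belongs to the spectrum of $H$ for suitable $H$ (Theorem \ref{spectrality}), and then deform $\phi$ to a linear mapping (Theorem \ref{main}). We begin with the usual sheaf associated with a generating function.

\begin{lem}\label{lem_sheaf}
Let $G$ be a $\cc^\infty$ Hamiltonian supported in $(0,1)\times\R^{2n}$. There are a complex of sheaves $F$ on $E$ and a class $\mu\in H^0(E;F)$ such that:
\begin{enumerate}
\item every nonzero covector of $\SSi(F)$ belongs to $\Lambda_G\times(0,\infty)$;
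\item $\mu$ vanishes on $(1,2)\times\Sp\times(-\infty,t)$ if $t<c(G)$;
\item $\mu$ does not vanish on $\{s\}\times\Sp\times\{t\}$ if $s>1$ and $t>c(G)$.
\end{enumerate}
\end{lem}
\begin{proof}
We use the notation of Section \ref{sect_spectral}. Let $W:=\{\xi\in R,\ S\le t\}\subset E\times\R^N$, and let $\pi$ be the projection to $E$. It is proper on $\overline W$. Set $F:=R\pi_*\kk_W[2n+i]$.

We have $\kk_W=\kk_{\{S\le t\}}\otimes\kk_{\{\xi\in R\}}$. By \cite[Propositions 5.3.3 and 5.4.14]{ks}, the covectors of $\SSi(\kk_W)$ have the form
$$\tau\,(dt-dS)-a\,d|\xi_+|^2+a'\,d|\xi_-|^2,\qquad \tau,a,a'\ge0,$$
where $\tau=0$ unless $t=S$, $a=0$ unless $|\xi_+|=r$, and $a'=0$ unless $|\xi_-|=r$. On the boundary of $R$ we have $S=Q$, so the $\xi$-component of this covector is $-(\tau+a)\,d|\xi_+|^2+(\tau+a')\,d|\xi_-|^2$. It vanishes there only if $\tau=a=a'=0$. In the interior of $R$, it vanishes with $\tau>0$ only if $\pa_\xi S=0$. Thus (1) follows from (M1).

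Let $\mu$ be the image of $\mu_0$ under the restriction morphism $\kk_{\{\xi\in R\}}\to\kk_W$. By proper base change, (3) follows from the definition of $c(G)$. Over $(1,2)\times\Sp\times(-\infty,t)$, this morphism factors through the constant sheaf on $\{\xi\in R,\ S(1,b,\xi)\le t\}$. The class $\mu_0$ vanishes on this set when $t<c(G)$, which gives (2).
\end{proof}

\begin{lem}\label{lem_limit}
Let $G$ be a Hamiltonian, and let $G_j$ be Hamiltonians as in Lemma \ref{lem_sheaf} with $\|G_j-G\|\to0$. Let $F_j$ be the corresponding complexes, and let $F$ be the cone of $\bigoplus_jF_j\to\prod_jF_j$. Then $\SSi(F)$ contains a nonzero covector with zero component along $\Sp$, at a point where $s=\frac32$ and $t=c(G)$.
\end{lem}
\begin{proof}
Let $\pi:E\to I\times\R$ be the projection, $V_j:=R\pi_*F_j$ and $V:=R\pi_*F$. The functor $R\pi_*$ commutes with products, and also with direct sums since $\pi$ is proper. Hence $V$ is the cone of $\bigoplus_jV_j\to\prod_jV_j$. The classes $\mu_j$ of Lemma \ref{lem_sheaf} form a class $(\mu_j)$ of $\prod_jV_j$. Let $\mu$ be the section of the cohomology sheaf $\mathcal H^0(V)$ that it induces. By (V1), $c(G_j)\to c(G)$.

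Let $t<c(G)$. For all large $j$, the class $\mu_j$ vanishes on $(1,2)\times(-\infty,t)$. On this set $(\mu_j)$ thus comes from a finite sum, and $\mu$ vanishes.

Let now $s>1$ and $t>c(G)$. If the germ of $\mu$ at $(s,t)$ were zero, the germ of $(\mu_j)$ would come from the stalk of $\bigoplus_jV_j$, which is the direct sum of the stalks. The germ of $\mu_j$ would then vanish for all large $j$, contrary to Lemma \ref{lem_sheaf} (3).

It follows that $\mathcal H^0(V)$ is not locally constant on any neighborhood of $(\frac32,c(G))$. As $\SSi(V)$ is closed and conic, (M2) shows that it contains a nonzero covector at this point. We conclude by (M1).
\end{proof}

We call a Hamiltonian $H$ on $U$ {\it elementary} if it is $\cc^3$, is supported in $(0,1)\times U$, and both $H$ and $(s,z)\mapsto\varphi_H^s(z)$ are semialgebraic.

\begin{lem}\label{lem_elementary}
An elementary Hamiltonian has finite spectrum. The elementary Hamiltonians on an open set $U$ are dense, for the norm $\|\cdot\|$, among all the Hamiltonians on $U$.
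\end{lem}
\begin{proof}
The fixed point set of $\varphi^1_H$ is semialgebraic, so it is a finite union of connected $\cc^1$ cells. By (\ref{eq_action}), $A_H(1,\cdot)$ is constant on each of them.

Let $W$ be a semialgebraic $\cc^4$ function with compact support in $U$. For small $u\ge0$, the equation
$$y-z=u\,X_W\Big(\frac{y+z}2\Big)$$
defines a semialgebraic $\cc^3$ isotopy $y=\chi^u(z)$, which is the identity outside the support of $W$. It is given by the generating function $uW$. By the Hamilton--Jacobi equation, it is the flow of $K_u(y):=W(\frac{y+z}2)$, where $y=\chi^u(z)$. The functions $K_u$ tend uniformly to $W$ as $u\to0$.

On a time interval of small length $\ell$, choose a nondecreasing semialgebraic $\cc^4$ function $u(s)$ going from $0$ to $\ell$, constant near the endpoints, with $\int|u'-1|\le\ell^2$. The isotopy $\chi^{u(s)}$ is generated by $u'(s)K_{u(s)}$, and $\int\max|u'K_u-W|\,ds=o(\ell)$.

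Every Hamiltonian on $U$ can be approximated by step functions of $s$ whose values are functions such as $W$. It remains to divide each step into short intervals and to concatenate the above isotopies.
\end{proof}

\begin{lem}\label{lem_continuity}
Let $\phi_k,\phi:U\to\R^{2n}$ be continuous injections on an open set $U\subset\R^{2n}$, with $\phi_k\to\phi$ locally uniformly. Then $c((\phi_k)_*H)\to c(\phi_*H)$ for every Hamiltonian $H$ on $U$.
\end{lem}
\begin{proof}
By (V1), it suffices to show that $(\phi_k)_*H\to\phi_*H$ uniformly. The supports stay in a compact set, so we only have to consider a convergent sequence $(s_k,y_k)\to(s,y)$.

If $y\notin\phi(U)$, then $(\phi_k)_*H(s_k,y_k)=0$ for large $k$. Suppose that $y=\phi(z)$, and let $B$ be a small ball centered at $z$. For large $k$ we have $\deg(\phi_k,B,y_k)=\deg(\phi,B,y)=\pm1$, so $y_k\in\phi_k(B)$. Hence $\phi_k^{-1}(y_k)\to z$, and $(\phi_k)_*H(s_k,y_k)\to H(s,z)$.
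\end{proof}

\begin{thm}\label{spectrality}
Let $\phi$ be a definable symplectic embedding of a convex open set $U$, and let $H$ be an elementary Hamiltonian on $U$. Then $c(\phi_*H)\in\spec(H)$.
\end{thm}
\begin{proof}
Let $G:=\phi_*H$. Choose $\cc^\infty$ Hamiltonians $G_j$ converging uniformly to $G$ and supported in $(0,1)\times K$, where $K$ is a fixed compact subset of $\phi(U)$. Let $F$ be the complex of Lemma \ref{lem_limit}.

On $\Lambda_{G_j}$, either both $x$ and $y$ belong to $K$, or $x=y$. So $p$ and $\sigma$ are bounded on $\Lambda_{G_j}$, independently of $j$. By (M4), the nonzero covectors of $\SSi(F)$ therefore have $\tau>0$. Passing to the limit in (\ref{eq_legendrian}), we see that they satisfy $t=0$ if $b=\infty$, and otherwise
\begin{gather}
\sigma=G_s(y),\label{eq_energy}\\
x=y\ \text{ and }\ \theta=t=0\quad\text{whenever }s<0\text{ or }y\notin K.\label{eq_initial}
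\end{gather}

Let $\Omega$ be the open set $\{\tau>0,\ b\neq\infty,\ y\in\phi(U)\}$, with coordinates $(s,\sigma,x,y,\theta,\tau)$. By (M3), $Z:=\SSi(F)\cap\Omega$ is a closed involutive subset of $\Omega$. We now parametrize the hypersurface (\ref{eq_energy}), which contains $Z$.

Let $P$ be given by Lemma \ref{lem_primitive}, and set $D:=\R^{2n}\times U\times\R\times(0,\infty)$. For $w=(x,z,v,\tau)\in D$ and $s\in I$, let $f(w,s)\in\Omega$ be the point with the same $s$, $x$, $\tau$ and with
$$y=\phi(\varphi_H^s(z)),\qquad\sigma=H_s(\varphi_H^s(z)),\qquad\theta=v+A_H(s,z)+P(\varphi_H^s(z)).$$
The mapping $f$ is a homeomorphism of $D\times I$ onto the subset of $\Omega$ defined by (\ref{eq_energy}). It is definable, because $A_H$ is definable by (\ref{eq_action}) and (P).

At generic points, (\ref{eq_alpha}), Lemma \ref{lem_primitive} and (\ref{eq_action}) give
\begin{align*}
f^*\alpha&=dv+dA_H+\varphi_H^*(dP-\phi^*\lambda)-H_s(\varphi_H^s(z))\,ds+\lambda_x\\
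&=dv-\lambda_z+\lambda_x .
\end{align*}
Hence $f^*\varpi=d\big(\tau(dv-\lambda_z+\lambda_x)\big)$, which is a polynomial form on $D$. By Proposition \ref{pro_propagation}, $f^{-1}(Z)$ is a union of fibers $\{w\}\times I$.

Consider the covector provided by Lemma \ref{lem_limit}. It has $s=\frac32$, $p=0$ and $t=c(G)$. If it does not lie in $\Omega$, then $b=\infty$ or $y\notin K$, so that $c(G)=0\in\spec(H)$.

Otherwise it equals $f(w,\frac32)$ for some $w=(x,z,v,\tau)$, and then $f(w,-\frac12)\in Z$ as well. Applying (\ref{eq_initial}) to the latter point, we get
$$x=\phi(z)\qquad\text{and}\qquad v+P(z)=0 .$$
At $s=\frac32$, the equation $p=0$ reads $x=\phi(\varphi_H^1(z))$. Since $\phi$ is injective, $\varphi_H^1(z)=z$. We conclude that
$$c(G)=\theta=v+A_H(1,z)+P(z)=A_H(1,z)\in\spec(H).\qedhere$$
\end{proof}

\begin{thm}\label{main}
Let $U\subset\R^{2n}$ be a convex open set, and let $\phi:U\to\R^{2n}$ be a continuous injective mapping, definable in an o-minimal structure, such that $\phi^*\omega=\omega$ almost everywhere. Then, for every Hamiltonian $H$ on $U$,
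$$c(\phi_*H)=c(H).$$
\end{thm}
\begin{proof}
By (V1) and Lemma \ref{lem_elementary}, we may assume that $H$ is elementary. By (V2), we may translate the source and the target so that $0\in U$, $\phi(0)=0$, and $\phi$ is differentiable at $0$ with symplectic differential.

We use the classical rescaling: for $z\in U$, set
$$\phi_\rho(z):=\frac{\phi(\rho z)}{\rho}\quad(0<\rho\le1),\qquad\phi_0:=d_0\phi .$$
Each $\phi_\rho$ is a definable symplectic embedding of $U$, and $\rho\mapsto\phi_\rho$ is continuous for locally uniform convergence. By Lemma \ref{lem_continuity}, the function $\rho\mapsto c((\phi_\rho)_*H)$ is continuous on $[0,1]$. By Theorem \ref{spectrality}, it takes its values in the finite set $\spec(H)$, so it is constant. Its value at $0$ is $c(H)$, by (V2).
\end{proof}

\begin{cor}\label{cor_squeeze}
Under the assumptions of Theorem \ref{main}, $c(\phi(V))=c(V)$ for every open set $V\subset U$. In particular, if there is a definable symplectic embedding of $B^{2n}(R)$ into $Z^{2n}(r)$, then $R\le r$.
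\end{cor}
\begin{proof}
The mapping $H\mapsto\phi_*H$ is a bijection between the Hamiltonians on $V$ and those on $\phi(V)$, which gives the first assertion. In the second situation, (V3) yields $\pi R^2=c(\phi(B^{2n}(R)))\le\pi r^2$.
\end{proof}

\begin{rem}
Since Hamiltonians have compact support, it is enough that the restriction of $\phi$ to every compact polytope of $U$ be definable. Theorem \ref{main} and Corollary \ref{cor_squeeze} thus apply to all continuous subanalytic injections with almost everywhere symplectic differential. Continuity cannot be dropped, as one sees by cutting a ball along a fine grid and translating the pieces into a thin cylinder.
\end{rem}

\subsection{Uniform limits of definable symplectic embeddings}
The conclusion of Theorem \ref{main} is stable under uniform limits. This gives the following form of the Eliashberg--Gromov theorem, in which the structure may depend on $k$.

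\begin{cor}\label{cor_eg}
Let $\phi_k:U\to\R^{2n}$ be definable symplectic embeddings converging locally uniformly to a continuous injection $\phi$. If $\phi$ is differentiable at $z_0$ and $d_{z_0}\phi$ is invertible, then $d_{z_0}\phi$ is symplectic.
\end{cor}
\begin{proof}
We may assume that $U$ is a ball centered at $z_0=0$ and that $\phi(0)=0$. Let $\Phi:=\phi\times\mathrm{id}_{\R^2}$ and $L:=d_0\Phi$. For $\rho>0$, the mapping $\Phi_\rho:=\rho^{-1}\Phi(\rho\,\cdot)$ is a locally uniform limit of definable symplectic embeddings of $\rho^{-1}U\times\R^2$.

Let $H$ be a Hamiltonian on $\R^{2n+2}$. By Theorem \ref{main} and Lemma \ref{lem_continuity}, $c((\Phi_\rho)_*H)=c(H)$ for small $\rho$. Letting $\rho\to0$, we get $c(L_*H)=c(H)$. So $L$ preserves the capacity of every ellipsoid. A linear isomorphism with this property satisfies $L^*\omega=\pm\omega$ (see \cite{eh} or \cite[Section 2.4]{ms}). The sign is $+$, because $L$ is the identity on the last factor.
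\end{proof}

\begin{rem}
Two questions are not settled here. We do not prove that a definable symplectic embedding is a uniform limit of smooth ones. Nor do we prove non-squeezing for arbitrary, non-definable, bi-Lipschitz mappings with almost everywhere symplectic differential. For these, our proof would require Proposition \ref{pro_propagation} for Lipschitz $f$, where Lemma \ref{lem_boundary} is not available.
\end{rem}

\end{document}
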